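\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\TT}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{One-dimensional instability and galloping of strong fast\\ shock layers in isentropic magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Answering a question of Barker, Humpherys, and Zumbrun, we prove that nonparallel shock layers in isentropic magnetohydrodynamics can be unstable in one space dimension. Consider a $\gamma$-law gas with $1<\gamma<2$ and constant transport coefficients, and any upstream state whose magnetic field is not parallel to the shock normal. Every sufficiently strong fast shock from this state has an unstable viscous profile at sufficiently small magnetic Prandtl number, and the number of unstable eigenvalues can be made arbitrarily large. The profile is monotone and transverse, and the underlying ideal shock satisfies the one-dimensional Lopatinski condition. Unstable fast shocks also exist for every $\gamma\ge1$, and for the heat-conducting ideal gas with $\gamma$ near $1$. In the isentropic case we show, with no simplicity or nonresonance hypothesis, that time-periodic ``galloping'' shocks bifurcate where stability is first lost. The proofs use no numerical computation. They reduce the eigenvalue problem in the resistive precursor to a forced Bessel equation, whose Stokes constant has imaginary part $\pi/e$.
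\end{abstract}

\section{Introduction}
In this paper we show that strong fast shock layers in isentropic magnetohydrodynamics (MHD) are unstable when magnetic diffusion dominates viscosity, and that the loss of stability produces time-periodic shocks. The instability is one-dimensional. It occurs for a polytropic gas with constant transport coefficients, at any nonzero angle between the upstream field and the shock normal.

The question comes from Barker, Humpherys, and Zumbrun \cite{BHZ}. They studied parallel shocks, whose profiles are purely gas-dynamical, and found stability in all of their asymptotic limits and numerical experiments. They left open the case of shocks that are not gas-dynamical and carry a large field. Following Texier and Zumbrun \cite{TZ}, they pointed out that an instability in that case should lead to Hopf bifurcation. We establish both the instability and the bifurcation.

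\subsection{Equations}
The coplanar isentropic MHD equations in Lagrangian coordinates are
\begin{equation}\label{MHD}
\begin{aligned}
v_t-u_x&=0,& u_t+(p+b^2/2)_x&=(\kappa u_x/v)_x,\\
w_t-Bb_x&=(\mu w_x/v)_x,\qquad& (vb)_t-Bw_x&=(\nu b_x/v)_x,
\end{aligned}
\end{equation}
with $p=av^{-\gamma}$, $a>0$, $\gamma\ge1$. Here $v$ is the specific volume, $u$ and $w$ are the normal and transverse velocities, and $B$ (a constant) and $b$ are the normal and transverse fields. The viscosities $\kappa,\mu$ and the magnetic diffusivity $\nu$ are positive constants.

In the notation of \cite{BHZ}, $(B,b)=(B_1^*,B_2)/\sqrt{\mu_0}$, $\kappa=2\mu+\eta$, and $\nu=1/\sigma\mu_0$. System \eqref{MHD} is the restriction of their system to the invariant subspace $u_3=B_3=0$, so our eigenfunctions and periodic solutions solve their equations too. The ratio $\kappa/\mu$ is unrestricted and may be given the usual value $4/3$.

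\subsection{Rescaled equations}
Consider a shock of speed $s<0$ and upstream volume $v_-$. Pass to the frame of the shock. Measure volume in units of $v_-$, velocity in units of $|s|v_-$, field in units of $|s|v_-^{1/2}$, $x$ in units of $\nu/|s|v_-^2$, and $t$ in units of $\nu/s^2v_-^2$. With $\dot f:=f_t+f_x$, we obtain
\begin{equation}\label{red}
\begin{aligned}
\dot v-u_x&=0,& \dot u+(p+b^2/2)_x&=(\kappa u_x/v)_x,\\
\dot w-Bb_x&=(\mu w_x/v)_x,\qquad& (vb)^{\textstyle\cdot}-Bw_x&=(b_x/v)_x,
\end{aligned}
\end{equation}
where now $v_-=1$ and the parameters have been replaced according to
\begin{equation}\label{scale}
a\to \frac{a}{s^2v_-^{\gamma+1}},\qquad
(B,b_-)\to\frac{(B,b_-)}{|s|v_-^{1/2}},\qquad
(\kappa,\mu)\to\frac{v_-}{\nu}(\kappa,\mu).
\end{equation}
The new $\kappa,\mu$ are the upstream \emph{magnetic Prandtl numbers}. They do not depend on $s$. By the symmetries of the equations we may take $B,b_-\ge0$, $u_-=1$, and $w_-=Bb_-$.

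\subsection{Families of shock profiles}
Let $y$ be the Eulerian coordinate along a profile, $dy=v\,dx$, and write $'=d/dy$. A profile has $u=v$ and satisfies
\begin{equation}\label{prof}
\kappa v'=h(v)+b^2/2-J,\qquad \mu w'=w-Bb,\qquad b'=vb-Bw-E,
\end{equation}
where $h(v)=v+p(v)$, $J=h(1)+b_-^2/2$, and $E=(1-B^2)b_-$. The rest points with $v>B^2$ are given by
\begin{equation}\label{RH}
w=Bb,\qquad b=\frac{E}{v-B^2},\qquad H(v):=h(v)+\frac{E^2}{2(v-B^2)^2}=J.
\end{equation}
A \emph{fast shock} is a pair of such rest points with $B^2<v_+<v_-=1$. It is \emph{nonparallel} if $b_->0$. Since $H$ is strictly convex, there is no third rest point with $v>B^2$, and $H_v(v_+)<0<H_v(1)$.

\begin{proposition}\label{profile}
A fast shock is a Lax $1$-shock satisfying the one-dimensional Lopatinski condition. The upstream state is a source of \eqref{prof}, and the downstream state is hyperbolic with a one-dimensional stable manifold. For all $\kappa,\mu>0$ there is a profile, unique up to translation and necessarily transverse. It satisfies $v'<0$ and $w',b'\ge0$.
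\end{proposition}

Let $v_*$ be the minimum point of $h$. We say that a nonparallel fast shock \emph{has a subshock} if $v_+<v_*$. In that case let $v_s\in(v_*,1)$ solve $h(v_s)=h(v_+)$. The \emph{resistive profile} equals the downstream state for $y>0$, and in the \emph{precursor} $y<0$ it is defined by
\begin{equation}\label{prec}
h(v)+b^2/2=J,\quad v\ge v_s,\qquad w=Bb,\qquad b'=(v-B^2)b-E,\qquad b(0)=b_+ .
\end{equation}
Thus $v$ jumps from $v_s$ to $v_+$ at $y=0$, while $w$ and $b$ are continuous.

\begin{proposition}\label{subshock}
Fix a fast shock with a subshock, and translate its viscous profiles so that $v(0)=v_*$. As $(\kappa,\mu)\to0$, the functions $v,w,b,w',b'$ stay bounded and converge to those of the resistive profile, uniformly outside any neighborhood of $y=0$. Moreover, for some $c_0,C>0$, we have $h_v(v)\ge c_0$ for $y\le-C\kappa$ and $h_v(v)\le-c_0$ for $y\ge C\kappa$.
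\end{proposition}

These two propositions are classical in substance; see \cite{G,CS,M}. Proofs in the form needed here are given in Appendix \ref{a:prof}.

\subsection{Spectral stability}
Solve \eqref{red} for the time derivatives of $(v,u,w,b)$, and let $L$ be the linearization about a profile. It is a closed operator on $\mathcal H:=H^1\times(L^2)^3$ with domain $(H^2)^4$. The profile is \emph{spectrally stable} if $L$ has no eigenvalue in $\{\Re\lambda\ge0\}\setminus\{0\}$, and \emph{unstable} if $L$ has an eigenvalue with $\Re\lambda>0$. Such eigenvalues are isolated and of finite multiplicity (Lemma \ref{resolvent}), so instability is an open condition on all the parameters.

\subsection{Analytical instability results}
\noindent{\bf The large-amplitude limit.} The main result concerns the fast Hugoniot curve through an arbitrary nonparallel state. It includes $\gamma=5/3$ and $\gamma=7/5$.

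\begin{theorem}\label{main}
Let $1<\gamma<2$. In \eqref{MHD}, fix $a$, $B$, and an upstream state with $b_-\ne0$. For every $N\ge1$ there is $s_N$ with the following property. For each fast shock from this state with $|s|\ge s_N$ there is $\kappa_0>0$ such that, whenever
\[
0<\kappa v_-/\nu<\kappa_0,\qquad 0<\mu v_-/\nu<\kappa_0,
\]
the viscous profile has at least $N$ distinct eigenvalues in $\{\Re\lambda>0,\ \Im\lambda>0\}$.
\end{theorem}

We deduce this from a result for all $\gamma\ge1$. In the rescaled variables put
\[
\eps:=p(v_+),\qquad \delta:=v_+/\eps,\qquad \Lambda:=\eps\log^3(1/\eps).
\]
When $\eps$ and $\delta$ are small, the downstream pressure is mostly magnetic and the subshock is strong.

\begin{theorem}\label{general}
For $\gamma\ge1$, $\alpha>0$, and $N\ge1$ there is $\eps_0>0$ with the following property. For each fast shock with $\eps<\eps_0$ and $\delta\le\eps^\alpha$ there is $\kappa_0>0$ such that, for $0<\kappa,\mu<\kappa_0$, the operator $L$ has at least $N$ distinct eigenvalues in
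\[
\{\Re\lambda>0,\ |\lambda-i\Lambda|<\Lambda/2\}.
\]
Such shocks exist for every value of the ratio $B/b_-\in[0,\infty)$.
\end{theorem}

\begin{corollary}\label{heat}
Consider the nonisentropic MHD equations for an ideal polytropic gas with constant viscosities, heat conductivity, and magnetic diffusivity. For every $N$ and all $\gamma>1$ sufficiently close to $1$, there are positive values of these coefficients and a fast shock profile with at least $N$ distinct eigenvalues in $\{\Re\lambda>0,\ \Im\lambda>0\}$.
\end{corollary}

\noindent{\bf Galloping.} We return to the isentropic equations.

\begin{theorem}\label{hopf}
Fix $\gamma\ge1$ and $\kappa,\mu>0$.
\begin{enumerate}
\item[(i)] Every unstable fast shock is the endpoint $\tau=1$ of a real analytic family of fast shocks, $0\le\tau\le1$, that is spectrally stable at $\tau=0$.
\item[(ii)] For any such family, let $\tau_*$ be the infimum of the unstable values of $\tau$. There are $\omega_*>0$ and sequences $\tau_k\to\tau_*$, $\omega_k\to\omega_*$ such that \eqref{red}, at parameter $\tau_k$, has a solution that is $2\pi/\omega_k$-periodic and nonconstant in $t$. Its difference from the profile tends to zero in $C(\R_t;H^1(\R_x))$ as $k\to\infty$.
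\end{enumerate}
\end{theorem}

\begin{remark}
The family constructed for (i) turns on the magnetic field at fixed compression ratio. One may instead follow the Hugoniot curve in Theorem \ref{main}, with transport coefficients fixed. Indeed, sufficiently weak shocks of a simple, genuinely nonlinear family of the MHD equations are spectrally stable \cite{HuZ,MaZ}. Part (ii) then gives galloping shocks bifurcating at a critical shock strength.
\end{remark}

\subsection{Discussion and open problems}
Earlier one-dimensional results for polytropic gases pointed toward stability. Isentropic gas-dynamical shocks of any amplitude are stable \cite{HH}, and strong heat-conducting ones are treated in \cite{H}. For MHD, stability is known for weak shocks \cite{HuZ,MaZ} and for fast shocks with small field \cite{GMWZ}. Parallel shocks are studied in \cite{FT,BHZ} and in the recent preprint \cite{SR}. The closest study of nonparallel shocks is that of Barker, Lafitte, and Zumbrun \cite{BLZ}, who found numerically that all the profiles they tested were stable, up to very high Mach numbers. They took $\nu=0$, which is the regime opposite to ours. The instabilities of slow shocks studied in \cite{FT,BMZ} are multidimensional and are inherited from the ideal equations.

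Hopf bifurcation from shock profiles was proved in \cite{SS,TZ} under the hypothesis that a simple pair of eigenvalues crosses the imaginary axis. Texier and Zumbrun asked whether such crossings occur in physical systems, and singled out MHD. Crossings were observed numerically in \cite{BFZ} for gas dynamics with a specially constructed equation of state. We know of no earlier proof of one-dimensional instability, or of galloping, for fast MHD shock layers.

The mechanism is as follows. In the precursor, nearly pressureless gas is slowed by a Lorentz force that hardly responds to density fluctuations. Denser gas is therefore slowed less, and fluctuations grow as they travel downstream. This amplification is a form of the acoustic instability discovered by Drury and Falle \cite{DF} in the precursors of cosmic-ray shocks. By itself it is convective and yields no eigenvalue. In our problem the amplified wave perturbs the electric field, and magnetic diffusion carries that perturbation upstream, where it forces a new density wave. The main tasks are to show that the coupling constant of this loop is nonzero (Lemma \ref{stokes}) and that the amplification outweighs the losses (Section \ref{s:proof}).

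Our proof gives no explicit values of $s_N$ or $\kappa_0$, and $\kappa_0$ depends on the shock. In particular, we make no claim about the limit $|s|\to\infty$ at fixed magnetic Prandtl number. The argument needs a large compression ratio, which explains the restriction on $\gamma$ in Corollary \ref{heat}. The heat-conducting gas with $\gamma=5/3$ remains open, as does the stability of the galloping solutions.

\section{The Evans system and its properties}\label{s:evans}
In Sections \ref{s:evans} and \ref{s:strong}, $(v,w,b)$ denotes the profile, $\rho=1/v$, and $g=h_v(v)=1+p_v(v)$.

\subsection{The Evans system}
The change of variables $dx=\rho\,dy+(1-\rho u)\,dt$ turns \eqref{red} into
\[
\begin{aligned}
\rho_t+(\rho u)_y&=0,&(\rho u)_t+(\rho u^2+p+b^2/2)_y&=\kappa u_{yy},\\
(\rho w)_t+(\rho uw-Bb)_y&=\mu w_{yy},\qquad& b_t+(ub-Bw)_y&=b_{yy}.
\end{aligned}
\]
Consider perturbations proportional to $e^{\lambda t}$. Let $\phi,\psi,\beta$ be the perturbations of $u,w,b$. Let $m$, $n$, $l+wm$, $A$ be antiderivatives of the perturbations of $\rho$, $\rho u$, $\rho w$, $b$. Since $\rho u=1$ on the profile, the integrated linearized equations are
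\begin{gather}
\begin{gathered}
m'=-\lambda\rho m-\rho^2\phi,\qquad n'=-\lambda m,\qquad l'=\rho\psi-w'm,\\
A'=\beta,\qquad \beta'=\lambda A+v\beta+b\phi-B\psi,
\end{gathered}\label{slow}\\
\kappa\phi'=g\phi+\lambda n-(1-p_v)\lambda vm+b\beta,\qquad
\mu\psi'=\psi+\lambda l-B\beta.\label{fast}
\end{gather}
We write $X=(m,n,l,A,\beta)$.

\begin{lemma}\label{EL}
If $\lambda\ne0$ and \eqref{slow}--\eqref{fast} has a nontrivial $H^1$ solution, then $\lambda$ is an eigenvalue of $L$.
\end{lemma}

\begin{proof}
By the equations, the solution lies in every $H^k$. The perturbation of $v$ is $-v^2m'=\phi+\lambda vm$, and that of the coordinate $x(y,t)$ is $m$. By the chain rule,
\[
(\phi+\lambda vm,\phi,\psi,\beta)-m\,\partial_x(v,v,w,b)
\]
lies in the kernel of $\lambda-L$. If it vanishes, its first two components give $m=0$. Then $\phi=\psi=\beta=0$, and $n,l,A$ are constant, hence zero.
\end{proof}

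\subsection{Limiting subspaces}
Fix a fast shock with a subshock. Set $\kappa=\mu=0$ in \eqref{fast}, use the resistive profile as background, and eliminate $\phi,\psi$. This gives a system of five equations on $y\ne0$. The \emph{resistive eigenvalue problem} is to find a nonzero $X\in H^1(\R\setminus\{0\})$ with
\begin{equation}\label{res}
X'=\mathbf A(y,\lambda)X\quad(y\ne0),\qquad [X]\in\C X_*,\qquad X_*:=([\rho],0,0,0,b_+[v]).
\end{equation}
Here brackets denote jumps at $y=0$.

At an endstate put $c^2=-p_v$. Then $c<1$ upstream and $c>1$ downstream. For a solution proportional to $e^{ky}$ write
\[
\Omega=\lambda+vk,\qquad Q=\Omega^2-c^2v^2k^2 .
\]
Elimination in \eqref{slow}--\eqref{fast} gives, when $kQ\ne0$,
\begin{equation}\label{vec}
\begin{gathered}
m=\frac{bk\beta}{Q},\qquad n=-\frac{b\lambda\beta}{Q},\qquad A=\frac\beta k,\qquad \Omega l=B\beta,\\
\Big(k-\frac\Omega k+B^2+\frac{b^2vk\Omega}{Q}\Big)\beta=B\lambda l .
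\end{gathered}
\end{equation}
The same elimination shows that the characteristic polynomial of $\mathbf A(\pm\infty,\lambda)$ is a nonzero multiple of
\begin{equation}\label{disp}
P(k)=Q\,\big(\Omega(k^2-\Omega)+B^2vk^2\big)+b^2vk^2\Omega^2 .
\end{equation}

\begin{lemma}\label{split}
For $\Re\lambda>0$ the matrices $\mathbf A(\pm\infty,\lambda)$ are hyperbolic. The unstable subspace at $-\infty$ has dimension one, and the stable subspace $S_+$ at $+\infty$ has dimension three.
\end{lemma}

\begin{proof}
If $k=i\xi$ with $\xi$ real, then $\Re\Omega>0$ and $Q\ne0$. The quantity
\[
-\frac{P}{Q\Omega}=\Omega+\xi^2+\frac{B^2v\xi^2}{\Omega}+\frac{b^2v\xi^2}{\Omega+c^2v^2\xi^2/\Omega}
\]
has positive real part, so $P\ne0$. The dimensions may therefore be counted as $\lambda\to+\infty$. In that limit the roots are asymptotic to $\pm\sqrt\lambda$, $-\lambda/v$, and $-\lambda/(v(1\pm c))$.
\end{proof}

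\subsection{The small-viscosity limit}
\begin{proposition}\label{persist}
Let $\lambda_0$ be an isolated eigenvalue of \eqref{res} with $\Re\lambda_0>0$. Every neighborhood of $\lambda_0$ contains an eigenvalue of $L$ for all sufficiently small $\kappa,\mu>0$.
\end{proposition}

\begin{proof}
Normalize the viscous profiles as in Proposition \ref{subshock}. We use repeatedly that a bounded family of multipliers, converging uniformly away from $y=0$, converges in norm as operators from $H^1(\R\setminus\{0\})$ to $L^2$. This follows from $H^1\subset L^\infty$.

\emph{Step 1: the fast equations.} Define
\[
K_\kappa f(y)=\frac1\kappa\int_0^y\exp\Big(\frac1\kappa\int_z^yg\Big)f(z)\,dz,\qquad
K^\mu f(y)=-\frac1\mu\int_y^\infty e^{(y-z)/\mu}f(z)\,dz .
\]
These solve $\kappa\phi'=g\phi+f$ with $\phi(0)=0$, and $\mu\psi'=\psi+f$. By the last assertion of Proposition \ref{subshock}, the kernel of $K_\kappa$ is bounded by $C\kappa^{-1}e^{-c_0|y-z|/\kappa}$. Hence $K_\kappa$ is uniformly bounded on $L^2$ and $L^\infty$. Also $K_\kappa1\to-1/g$ uniformly away from $0$, where the limit refers to the resistive profile. Since $y$ and $z$ lie on the same side of $0$,
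\[
\|K_\kappa f-fK_\kappa1\|_{L^2}\le C\kappa\|f'\|_{L^2(\R\setminus\{0\})}.
\]
Thus $K_\kappa\to-1/g$ in norm from $H^1(\R\setminus\{0\})$ to $L^2$. Likewise $K^\mu$ is uniformly bounded on $L^2$ and, since $-K^\mu$ is an approximate identity, $K^\mu\to-1$ in the same operator norm.

\emph{Step 2: removal of the singular term.} Fix $\chi\in C_c^\infty(\R)$ equal to $1$ near $0$. For $(\tilde X,\xi)\in H^1(\R)\times\C$ set
\begin{align*}
X&=\tilde X+\xi\chi\Theta,\qquad\Theta:=(\rho,0,0,0,bv),\qquad \psi=K^\mu(\lambda l-B\beta),\\
\phi&=\xi\chi v'+K_\kappa\big(\lambda n-(1-p_v)\lambda vm+b\beta-\xi\chi bb'-\xi\kappa\chi'v'\big).
\end{align*}
Since $\kappa v''=gv'+bb'$, equations \eqref{fast} hold. Let $\mathcal T_{\kappa,\mu}(\lambda)(\tilde X,\xi)\in L^2$ be $X'$ minus the right side of \eqref{slow}. This operator is polynomial in $\lambda$.

The only terms of $\mathcal T_{\kappa,\mu}$ containing the unbounded function $v'$ without a factor $\kappa$ combine to
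\[
\xi\chi\big(\Theta'-v'(-\rho^2,0,0,0,b)\big)=\xi\chi\,(0,0,0,0,vb').
\]
Also $\kappa\chi'v'\to0$ uniformly, by \eqref{prof}. The arguments of $K_\kappa$ and $K^\mu$ converge in $L^2$, uniformly for $(\tilde X,\xi)$ bounded, and their limits are bounded in $H^1(\R\setminus\{0\})$. By Step 1, $\mathcal T_{\kappa,\mu}(\lambda)$ converges in operator norm, locally uniformly in $\lambda$, to a limit $\mathcal T_0(\lambda)$. The resistive profile satisfies $gv'+bb'=0$ for $y\neq0$, so
\[
\mathcal T_0(\lambda)(\tilde X,\xi)=X'-\mathbf AX\quad\text{on }y\ne0 .
\]
In the limit, $(\tilde X,\xi)\mapsto X$ is an isomorphism onto $\{X\in H^1(\R\setminus\{0\}):[X]\in\C X_*\}$, because $[\Theta]=X_*$.

\emph{Step 3: conclusion.} Let $\Re\lambda>0$. By Lemma \ref{split}, $d/dy-\mathbf A$ has exponential dichotomies on both half-lines. It therefore maps $H^1(\R\setminus\{0\})$ onto $L^2$ with a kernel of dimension $1+3$. The jump condition has codimension four, so $\mathcal T_0(\lambda)$ is Fredholm of index zero.

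Choose a small closed disc about $\lambda_0$, in the open right half-plane, on whose boundary $\mathcal T_0$ is invertible. For small $\kappa,\mu$, the operator $\mathcal T_{\kappa,\mu}$ is Fredholm of index zero in the disc and has a uniformly bounded inverse on the boundary. Suppose that it is invertible throughout the disc along a sequence $(\kappa,\mu)\to0$. The maximum principle then bounds $\mathcal T_{\kappa,\mu}(\lambda_0)^{-1}$ uniformly, so $\mathcal T_0(\lambda_0)$ is injective, a contradiction.

Hence $\mathcal T_{\kappa,\mu}(\lambda)$ has a kernel element $(\tilde X,\xi)\neq0$ at some point of the disc. The corresponding $H^1$ solution of \eqref{slow}--\eqref{fast} is nontrivial: either $\phi(0)=\xi v'(0)\ne0$, or $\xi=0$ and $X=\tilde X\ne0$. Lemma \ref{EL} completes the proof.
\end{proof}

\section{The strong shock limit}\label{s:strong}
We now study \eqref{res} along an arbitrary sequence of fast shocks with $\eps\to0$ and $\delta\le\eps^\alpha$. Put
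\[
R=\log^3(1/\eps),\qquad \lambda=\Lambda\zeta=\eps R\zeta,\qquad \zeta\in\DD:=\{|\zeta-i|<1/2\}.
\]
Estimates are uniform in $\zeta\in\DD$ unless stated otherwise, and fractional powers are principal. The letter $\theta$ denotes a positive exponent that may decrease from line to line. The sign $\lesssim$ denotes inequality up to a factor $CR^C$. Such a factor can always be absorbed into $\eps^\theta$.

\subsection{The precursor}
We have $v_+=\eps\delta$ and $-p_v(v_+)=\gamma/\delta>1$. From \eqref{RH},
\begin{equation}\label{jump}
b_-=\frac{v_+-B^2}{1-B^2}\,b_+\le v_+b_+,\qquad
\frac{b_+^2-b_-^2}{2}=1+a-v_+-\eps,\qquad a=\eps v_+^\gamma .
\end{equation}
Thus $b_+\to\sqrt2$, the shock is nonparallel and has a subshock, and
\begin{equation}\label{small}
b_-,\ E,\ B^2,\ J-1=O(\eps\delta).
\end{equation}
Since $h(\eps)=\eps(1+\delta^\gamma)\le h(v_+)=\eps(1+\delta)$, we also have $\eps\le v_s\le\eps(1+\delta)$.

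Let $y_1<0$ be the point at which $v=1/2$. Normalize the mass coordinate by $x=1+\int_{y_1}^y\rho$, and let $T$ be its value at the subshock.

\begin{lemma}\label{precursor}
For $1\le x\le T$,
\begin{gather*}
p_v,\ vp_{vv}=O(\delta),\qquad b^2=2-2v+O(\delta v),\qquad b'=bv+O(\delta v),\qquad v'=-b^2v+O(\delta v),\\
v\le 2/x,\qquad \rho_x=2+O(x^{-1}+\delta),\qquad xv=\tfrac12+O(x^{-1/2}+\delta).
\end{gather*}
In particular $b\ge1/2$, and $2\eps T=1+O(\eps^\theta)$.
\end{lemma}

\begin{proof}
Since $v\ge\eps$, we have $p(v)=\eps(v_+/v)^\gamma\le\delta v$. The first line follows from this, \eqref{prec}, \eqref{small}, and $gv'=-bb'$. Next, $\rho_x=-v'/v=2-2v+O(\delta)$ lies in $[1/2,3]$, and $\rho=2$ at $x=1$. Hence $x/2\le\rho\le3x$, and then $\rho=2x+O(\log x+\delta x)$. Finally $\rho=1/v_s$ at $x=T$.
\end{proof}

\subsection{Limiting eigenbasis at $+\infty$}
\begin{lemma}\label{down}
For small $\eps$ there is a linear functional
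\begin{equation}\label{ell}
\ell_\lambda(X)=\beta+b_+v_+v_s\,m+(1+e_1)\sqrt\lambda\,A+\lambda(e_2n+e_3l),
\end{equation}
with $e_j$ analytic in $\zeta\in\DD$ and $e_j=O(\eps^\theta)$, whose kernel for $\Re\lambda>0$ is $S_+\oplus\C X_*$.
\end{lemma}

\begin{proof}
At the downstream state $v=\eps\delta$, $c^2=\gamma/\delta$, $B^2<v$, and $v/\lambda=O(\delta)$. Substitution in \eqref{disp} gives, for bounded $z$ and up to errors $O(\eps^\theta)$,
\[
\frac{P(z\sqrt\lambda)}{\lambda^4}=z^2-1,\qquad
\frac{c^2v^2}{\lambda^5}P\Big(\frac{z\lambda}{cv}\Big)=z^2(1-z^2),\qquad
-\frac{v^2}{c^2\lambda^5}P\Big(\frac{(z-1)\lambda}{v}\Big)=z(z-1)^4 .
\]
By Rouch\'e's theorem there are three simple roots, analytic on $\DD$, equal to
\[
k_1=-\sqrt\lambda,\qquad k_2=-\lambda/(cv),\qquad k_3=-\lambda/v
\]
up to factors $1+O(\eps^\theta)$. Their real parts are negative at $\zeta=i+1/4$. By Lemma \ref{split} and connectedness, they are the three stable roots throughout $\DD\cap\{\Re\zeta>0\}$.

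The corresponding values of $Q$ are asymptotic to $\lambda^2$, $-b^2v\lambda$, and $-c^2\lambda^2$; the second is obtained from $P(k_2)=0$. Formulas \eqref{vec} give analytic eigenvectors $X_1,X_2,X_3$ as follows. For $X_3$ we determine $\beta$ from the last equation of \eqref{vec}, in which the coefficient of $\beta$ is $k_3(1+o(1))$.
\[
\begin{array}{c|ccccc}
 &m&n&l&A&\beta\\ \hline
X_1&O(1/\lambda)&O(\lambda^{-1/2})&O(B\lambda^{-1/2})&1&k_1\\
X_2&O(1/(cv))&1&O(\delta)&O(v)&O(v)\\
X_3&O(\delta/\lambda)&O(\delta)&1&O(v)&O(v)
\end{array}
\]
The map $\pi X=(\beta+b_+v_+v_sm,\ \sqrt\lambda A,\ \lambda n,\ \lambda l)$ has kernel $\C X_*$, since $v_+v_s[\rho]=-[v]$. Up to errors $O(\eps^\theta)$,
\[
\lambda^{-1/2}\pi X_1=(-1,1,O(1),0),\qquad
\lambda^{-1}\pi X_2=(0,0,1,0),\qquad
\lambda^{-1}\pi X_3=(0,0,0,1).
\]
These vectors are independent, and they are annihilated by a unique row vector $(1,1+e_1,e_2,e_3)$, for which $e_j=O(\eps^\theta)$.
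\end{proof}

\subsection{A forced Bessel equation}
For $|\arg Z|<\pi$ let
\[
G_1=\sqrt Z\,I_1(2\sqrt Z)=\sum_{j\ge1}\frac{Z^j}{j!\,(j-1)!},\qquad G_2=2\sqrt Z\,K_1(2\sqrt Z),
\]
where $I_1,K_1$ are the modified Bessel functions. We use the following standard facts \cite{W}. Both functions solve $G_{ZZ}=G/Z$, and $G_{1,Z}G_2-G_1G_{2,Z}=1$. The function $G_2-G_1\log Z$ is entire and real on $\R$. As $Z\to\infty$ in a closed subsector,
\[
G_1\sim\frac{Z^{1/4}e^{2\sqrt Z}}{2\sqrt\pi},\qquad G_{1,Z}\sim Z^{-1/2}G_1 .
\]
Finally, $G_2$ and $G_{2,Z}$ are $O(|Z|^{1/4}|e^{-2\sqrt Z}|)$ for large $Z$, up to and including $\arg Z=\pi$.

Define
\begin{align}
G(Z)&=G_1(Z)\Big(1+\int_0^Ze^sG_2(s)\,ds\Big)-G_2(Z)\int_0^Ze^sG_1(s)\,ds,\label{G}\\
F(Z)&=\int_0^Z\frac{e^{-s}G(s)}{s}\,ds+e^{-Z}\,\frac{G+G_Z}{Z}.\label{F}
\end{align}
Then $G=Z+O(Z^2)$ and $G_Z=1+O(Z)$ near $0$, and
\begin{equation}\label{bessel}
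G_{ZZ}=G/Z+e^Z .
\end{equation}

\begin{lemma}\label{stokes}
There is a constant $\Gamma$ with $\Im\Gamma=\pi/e$ such that, uniformly as $Z\to\infty$ in the sector $\pi/2\le\arg Z\le2\pi/3$,
\[
F(Z)=\big(\Gamma+o(1)\big)\frac{e^{-Z+2\sqrt Z}}{2\sqrt\pi\,Z^{9/4}} .
\]
\end{lemma}

\begin{proof}
In this sector $|e^s|\le1$. The second term of \eqref{G}, and the corresponding term of $G_Z$, therefore grow at most polynomially. The function $e^sG_2(s)$ is $O(e^{-c_0\sqrt{|s|}})$ in the whole quadrant $\pi/2\le\arg s\le\pi$. Rotating the contour to the negative axis, we obtain
\[
G=(\Gamma+o(1))G_1,\qquad G_Z=(\Gamma+o(1))G_{1,Z},\qquad
\Gamma:=1-\int_0^\infty e^{-r}G_2(-r+i0)\,dr .
\]
Since $\Im G_2(-r+i0)=\pi G_1(-r)$,
\[
\Im\Gamma=-\pi\int_0^\infty e^{-r}G_1(-r)\,dr=-\pi\sum_{j\ge1}\frac{(-1)^j}{(j-1)!}=\frac\pi e .
\]
By \eqref{bessel}, $F_Z=1/Z-e^{-Z}G_Z/Z^2$, and so
\[
\frac{d}{dZ}\Big(F-e^{-Z}\Big(\frac{G_Z}{Z^2}+\frac{G}{Z^3}\Big)\Big)
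=\frac1Z-\frac1{Z^2}+e^{-Z}\Big(\frac{G_Z}{Z^3}+\frac{3G}{Z^4}\Big).
\]
The right side is $O(|Z|^{-13/4}|e^{-Z+2\sqrt Z}|)$. Along each ray of the sector, $\Re(-Z+2\sqrt Z)$ increases at a rate at least $|Z|^{-1/2}/2$. The integral of the right side from $|Z|=1$ is therefore $O(|Z|^{-11/4}|e^{-Z+2\sqrt Z}|)$. Hence $F\sim e^{-Z}G_Z/Z^2$, which is the assertion.
\end{proof}

\subsection{The decaying solution at $-\infty$}
On $1\le x\le T$ introduce
\[
Z=\lambda x,\qquad f=m/x,\qquad q=\lambda m+m_x=-\phi/v,\qquad Y=(f,q,A,n,l).
\]
The first equation of \eqref{fast}, with $\kappa=0$, reads
\begin{equation}\label{mom}
b\beta=-\lambda n+v\big(gq+(1-p_v)\lambda m\big).
\end{equation}
Thus $Y$ determines $X$, and Lemma \ref{precursor} gives
\begin{equation}\label{beta}
|\beta|\le C(1+|Z|)\,|Y|/x .
\end{equation}
Differentiating \eqref{mom} and using \eqref{slow}, we find
\begin{align*}
gq_x={}&-(1-p_v)\lambda(q+v'm)-p_v\lambda^2m-(gv'+b^2v)q-vv'p_{vv}(q-\lambda m)\\
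&+b\lambda A+(b'+bv)\beta-bB\psi,
\end{align*}
where $\psi=B\beta-\lambda l$. The remaining equations are
\[
xf_x=q-(1+Z)f,\qquad A_x=v\beta,\qquad n_x=-\lambda vm,\qquad l_x=\psi-Bvb'm .
\]
Now use Lemma \ref{precursor}, \eqref{beta}, and $B\le\delta^{1/2}$. For every $\lambda\in\C$ we obtain
\begin{equation}\label{Yeq}
xY_x=(\mathcal A(Z)+\mathcal E)Y,\qquad |\mathcal E|\le C(1+|Z|)^2(x^{-1/2}+\delta^{1/2}),
\end{equation}
where
\[
\mathcal A(Z)Y=\big(q-(1+Z)f,\ \ Z(f-q+\sqrt2A),\ \ 0,\ \ -Zf/2,\ \ -Zl\big).
\]
By \eqref{bessel}, the model system $xY_x=\mathcal A(Z)Y$ has the solution
\[
Y_*(Z)=\Big(\frac{2e^{-Z}G}{Z},\ \ 2e^{-Z}G_Z,\ \ \sqrt2,\ \ -\int_0^Z\frac{e^{-s}G(s)}s\,ds,\ \ 0\Big).
\]
We measure errors with the nondecreasing weight
\[
\Psi(x)=\exp\int_0^x\Big(\Re\big(\sqrt{\lambda/r}-\lambda\big)\Big)^+dr .
\]

\begin{lemma}\label{up}
For small $\eps$ there is a nonzero solution $X^-$ of $X'=\mathbf AX$ on $y<0$, analytic in $\zeta\in\DD$ and exponentially decaying at $-\infty$, such that
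\[
|Y(x)|\lesssim\Psi(x),\qquad Y(x)=Y_*(\lambda x)+O(\eps^\theta\Psi(x))\qquad (T/2\le x\le T).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the region $y\le y_1$.} Translate $y_1$ to the origin for this step. By \eqref{prec}, \eqref{small}, and monotonicity, the profile converges uniformly on $y\le0$ to $v=(1+e^{2y})^{-1}$, $b=\sqrt{2-2v}$. As $(\eps,\lambda)\to0$, the matrix $\mathbf A$ therefore converges uniformly on $y\le0$. At $-\infty$ the limiting system is $m'=n'=l'=0$, $A'=\beta'=\beta$, with eigenvalues $0,0,0,0,1$.

Apply the roughness theorem for exponential dichotomies \cite{Co} to $\mathbf A-\frac12I$. For small $\eps$ and $|\lambda|\le r_0$, with $r_0$ independent of $\eps$, the solutions that are $O(e^{y/2})$ form a line. This line depends analytically on $\lambda$ and continuously on the coefficients in the supremum norm. At $\lambda=0$ it is spanned by the translational solution
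\begin{equation}\label{transl}
X=\big(\rho-1,\ 0,\ B(b-b_-),\ b-b_-,\ b'\big),\qquad(\phi,\psi)=(v',w'),
\end{equation}
whose exponential decay rate tends to $1$ as $\eps\to0$. Normalize $X^-$ by $A=b-b_-$ at $y_1$; this value tends to $1$. After decreasing $r_0$, the vector $Y(1)$ is analytic and uniformly bounded for $|\lambda|\le r_0$.

\emph{Step 2: an intermediate point.} By \eqref{Yeq} there is a constant $K\ge1$ such that $|xY_x|\le K|Y|$ whenever $|Z|\le1$. Put $x_0=\eps^{-1/(2K+2)}$. Then $|Y(x_0)|\le Cx_0^K$ for $|\lambda|\le1/x_0$. For $\lambda\in\Lambda\DD$, Cauchy's estimate gives
\[
\big|Y(x_0)-Y(x_0)|_{\lambda=0}\big|\le C|\lambda|x_0^{K+1}=O(\eps^\theta).
\]
By \eqref{transl} and Lemma \ref{precursor}, $Y(x_0)|_{\lambda=0}=(2,2,\sqrt2,0,0)+O(\eps^\theta)$. The same expansion holds for $Y_*(\lambda x_0)$. Hence
\begin{equation}\label{match}
Y(x_0)=Y_*(\lambda x_0)+O(\eps^\theta).
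\end{equation}

\emph{Step 3: the model propagator.} We claim that the propagator $\mathcal S$ of the model system satisfies
\begin{equation}\label{prop}
|\mathcal S(x,\bar x)|\lesssim\Psi(x)/\Psi(\bar x),\qquad 1\le\bar x\le x\le T.
\end{equation}
Note that $|Z|\le CR$ on this range. First consider $(f,q)$ with $A=0$. Where $|Z|\le1$, the pair $(f-q,q)$ satisfies a system with matrix $x^{-1}(\operatorname{diag}(-1,0)+O(|Z|))$, whose forward propagator is bounded. Where $|Z|\ge1$, the variables $q_\pm=q\pm\sqrt Zf$ satisfy
\[
x\,\partial_xq_\pm=(-Z\pm\sqrt Z)\,q_\pm\mp\tfrac14(q_+-q_-).
\]
Since $\Re\sqrt Z\ge0$, Gronwall's inequality gives \eqref{prop} for this block. The component $l$ has propagator $e^{-\lambda(x-\bar x)}$, which obeys the same bound. The constant forcing by $A$ and the component $n$ are handled by Duhamel's formula, using $|\lambda|T\le CR$ and the monotonicity of $\Psi$. This proves \eqref{prop}.

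Finally, $\int_{x_0}^T|\mathcal E|\,dx/x=O(\eps^\theta)$. Write Duhamel's formula for \eqref{Yeq} starting from $x_0$, divide by $\Psi$, and use \eqref{match} and \eqref{prop}. Both estimates follow on $[x_0,T]\supset[T/2,T]$.
\end{proof}

\subsection{Proof of instability}\label{s:proof}
Define the Evans function of the resistive problem by
\[
D(\lambda):=\ell_\lambda\big(X^-(0^-,\lambda)\big),\qquad\lambda\in\Lambda\DD .
\]
It is analytic on the whole disc. By Lemmas \ref{split} and \ref{down}, its zeros with $\Re\lambda>0$ are exactly the eigenvalues of \eqref{res} in that part of the disc.

\begin{proposition}\label{zeros}
Let $\DD'\subset\DD$ be an open disc centered on the imaginary axis. For small $\eps$, the function $\zeta\mapsto D(\Lambda\zeta)$ has a zero in $\DD'$, and it has no zero in $\DD\cap\{\Re\zeta\le0\}$.
\end{proposition}

\begin{proof}
From now on $Z=\lambda T$, so that $Z/R\to\zeta/2$ uniformly. At $x=T$ we have $b=\sqrt2+O(\eps)$ and $v=(1+O(\eps^\theta))\lambda/(2Z)$. Insert Lemma \ref{up} into \eqref{mom} and compare with \eqref{F}. This gives
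\[
\beta=\lambda F(Z)/\sqrt2+O(\eps^{1+\theta}\Psi(T)),\qquad |\beta|\lesssim\eps\Psi(T).
\]
The terms of \eqref{ell} containing $m,n,l$ are $O(\eps^{1+\theta}\Psi(T))$, because $v_+v_sT=O(\eps\delta)$. Therefore
\begin{equation}\label{Dform}
D=(1+e_1)\sqrt\lambda\,A(T)+\lambda F(Z)/\sqrt2+O(\eps^{1+\theta}\Psi(T)).
\end{equation}
In particular $|D|\le e^{CR}$ on $\Lambda\DD$, since $\Psi(T)\le e^{CR}$.

\emph{Case $\Re\zeta>0$.} For fixed $\zeta$ we have $\log\Psi(T)\le|\zeta|/\Re\zeta$. Hence $A(T)\to\sqrt2$, and
\begin{equation}\label{right}
D=\sqrt{2\lambda}\,(1+o(1)).
\end{equation}

\emph{Case $\Re\zeta\le0$.} Now $\Psi(x)=|e^{-\lambda x+2\sqrt{\lambda x}}|$, so $\Psi(T/2)/\Psi(T)\le e^{-c_0\sqrt R}=o(\eps)$. By \eqref{beta}, $|A_x|=|v\beta|\lesssim\eps^2\Psi(T)$ on $[T/2,T]$. Thus
\[
|A(T)|\lesssim\Psi(T/2)+\eps\Psi(T)\lesssim\eps\Psi(T),
\]
and the first term of \eqref{Dform} can be absorbed into the error. On the other hand, $\pi/2\le\arg Z\le2\pi/3$, and Lemma \ref{stokes} with $\Gamma\ne0$ shows that $|\lambda F(Z)|$ is comparable to $\eps R^{-5/4}\Psi(T)$. Consequently, uniformly on $\DD\cap\{\Re\zeta\le0\}$,
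\begin{equation}\label{left}
D=\big(\Gamma+o(1)\big)\frac{\lambda\,e^{-Z+2\sqrt Z}}{2\sqrt{2\pi}\,Z^{9/4}}\ne0 .
\end{equation}

Since $\log(1/\eps)=o(R)$, formulas \eqref{right} and \eqref{left} give
\[
R^{-1}\log|D(\Lambda\zeta)|\longrightarrow\tfrac12\max\{-\Re\zeta,0\}\qquad\text{for each }\zeta\in\DD .
\]
Suppose that $D(\Lambda\zeta)$ has no zero in $\DD'$ along a subsequence. The functions on the left are then harmonic in $\DD'$ and uniformly bounded above. By Harnack's inequality they are locally uniformly bounded, so their limit is harmonic in $\DD'$. But the limit is not differentiable on the imaginary axis. This contradiction proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Apply Proposition \ref{zeros} to $N$ disjoint discs. The sequence of shocks was arbitrary, so there is $\eps_0$ such that \eqref{res} has $N$ distinct eigenvalues in $\Lambda\DD\cap\{\Re\lambda>0\}$ whenever $\eps<\eps_0$ and $\delta\le\eps^\alpha$. They are isolated because $D\not\equiv0$. Proposition \ref{persist} gives $N$ nearby eigenvalues of $L$ for small $\kappa,\mu$.

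For the last assertion, prescribe small $\eps,\delta$ and the ratio $B/b_-$. Put $v_+=\eps\delta$, and define $a$ and $b_+$ by the third and first relations of \eqref{jump}. As $b_-$ increases from $0$ subject to $B^2<v_+$, the quantity $b_+^2-b_-^2$ runs from $0$ to $\infty$. So the second relation holds for some $b_-$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{scale}, the rescaled parameters are $a=a_0/s^2$, $B=B_0/|s|$, and $b_-=b_0/|s|$, with $a_0,b_0>0$ fixed. For large $|s|$ we have $H_v(1)>0$, while $H\to\infty$ as $v\downarrow B^2$. There is thus exactly one fast shock of speed $s$. As $|s|\to\infty$ we have $J\to1$ and, since $\gamma<2$,
\[
H(r/|s|)\to b_0^2/(2r^2)\qquad\text{for each }r>0 .
\]
It follows that $|s|v_+\to b_0/\sqrt2$. Hence $\eps=av_+^{-\gamma}$ is of order $|s|^{\gamma-2}$, and $\delta$ is of order $|s|^{1-\gamma}$. Theorem \ref{general} applies with any $0<\alpha<(\gamma-1)/(2-\gamma)$.
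\end{proof}

\begin{proof}[Proof of Corollary \ref{heat}]
Let $\vartheta$ be the temperature, normalized by $\vartheta_-=1$. The equations are \eqref{red} with $p=a\vartheta/v$, together with
\[
\dot\vartheta=(\chi_0\vartheta_x/v)_x+\frac{\gamma-1}{a}\Big(\frac{\kappa u_x^2+\mu w_x^2+b_x^2}{v}-pu_x\Big).
\]
Here $\chi_0>0$ is the ratio of heat conductivity to specific heat, and we hold it fixed. By conservation of total energy, profiles satisfy \eqref{prof} with this pressure and
\[
\chi_0\vartheta'=\vartheta-1+(\gamma-1)\,\Xi(v,w,b,\vartheta),
\]
where $\Xi$ is smooth, independent of $\gamma$, and zero at the upstream state.

At $\gamma=1$, take $\vartheta\equiv1$ and an unstable isothermal profile from Theorem \ref{general}. In the enlarged ODE the upstream state is still a source, and the downstream state is still hyperbolic with a one-dimensional stable manifold. The connection therefore persists for $\gamma$ near $1$ and varies continuously in every $C^k(\R)$ norm. It is a Lax $1$-shock, since the characteristic speeds tend to the isothermal ones together with the speed $1$.

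The linearized operators depend continuously on $\gamma$ in norm from $(H^2)^5$ to $\mathcal H\times L^2$. At $\gamma=1$ the operator is block triangular. Its diagonal blocks are $L$ and $\partial_x(\chi_0/v)\partial_x-\partial_x$, and the latter has no spectrum in $\Re\lambda>0$. The unstable eigenvalues of $L$ are thus isolated eigenvalues of finite multiplicity of the full operator, and they persist \cite[Ch.~IV, \S3]{K}.
\end{proof}

\section{Bifurcation to galloping shocks}\label{s:hopf}
Fix a real analytic family of fast shocks, $0\le\tau\le1$, and normalize the profiles by $v(0)=(1+v_+)/2$. They are transverse connections between hyperbolic rest points. Hence they depend analytically on $\tau$ and approach their endstates at a uniform exponential rate. We write $W=(\tilde v,\tilde z)$, $\tilde z=(\tilde u,\tilde w,\tilde b)$, for a Lagrangian perturbation, and $L_\tau$ for the linearized operator.

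\subsection{Bounds on the unstable spectrum}
\begin{lemma}\label{resolvent}
The spectrum of $L_\tau$ in $\{\Re\lambda\ge0\}\setminus\{0\}$ consists of isolated eigenvalues of finite multiplicity. Locally they are the zeros of a function analytic in $(\lambda,\tau)$. There is $C$, independent of $\tau$, such that they lie in $C^{-1}<|\lambda|<C$. For $\Re\lambda\ge0$ and $|\lambda|\ge C$,
\begin{equation}\label{hf}
\|\tilde v\|_{H^1}+\|\tilde z\|_{H^2}+|\lambda|\,\|\tilde z\|_{L^2}\le C\|(\lambda-L_\tau)W\|_{\mathcal H}.
\end{equation}
\end{lemma}

\begin{proof}
The argument follows standard Evans function theory \cite{GZ}. Estimate \eqref{hf} is proved in Appendix \ref{a:energy}. At either endstate, a solution $e^{\lambda t+i\xi x}W$ of the linearized equations satisfies
\[
\Re\lambda\,\big(|p_v||\tilde v|^2+|\tilde u|^2+|\tilde w|^2+v|\tilde b|^2\big)
+\frac{\xi^2}{v}\big(\kappa|\tilde u|^2+\mu|\tilde w|^2+|\tilde b|^2\big)=0 .
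\]
If $\Re\lambda\ge0$ and $\xi\ne0$, then $\tilde z=0$, and the momentum equation gives $\tilde v=0$. If $\xi=0$, then $\lambda W=0$. So on $\{\Re\lambda\ge0\}\setminus\{0\}$ the eigenvalue ODE has hyperbolic limits, and $\lambda-L_\tau$ is Fredholm with constant index \cite{P}.

Let $U=(v,u,w,vb)$, and let $\Phi$ be $-\lambda^{-1}$ times the linearized total flux, so that $\Phi_x$ is the perturbation of $U$. In the variables $(\Phi,\tilde z)\in\C^7$, the eigenvalue ODE has coefficients analytic in $(\lambda,\tau)$, including at $\lambda=0$. At $\lambda=0$ the equation for $\tilde z$ is the linearized profile equation. For small $\lambda$, each limiting matrix has three eigenvalues near those of the profile equation. The other four are $-\lambda/\alpha_j+o(\lambda)$, where the $\alpha_j$ are the characteristic speeds at that endstate.

By Proposition \ref{profile}, for small $\lambda>0$ the unstable subspace at $-\infty$ belongs to the three eigenvalues of the first kind. The stable subspace at $+\infty$ belongs to one eigenvalue of the first kind and to the three with $\alpha_j>0$. The dimensions add to seven, so the index is zero. Together with \eqref{hf}, this gives the first assertion.

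The positive speeds are separated from the negative one, so both subspaces continue analytically through $\lambda=0$. The conjugation lemma \cite{MeZ} reduces an exponentially convergent analytic system to its constant-coefficient limit on each half-line, by an analytic change of variables tending to the identity. It gives, locally on $\{\Re\lambda\ge0\}\times[0,1]$, an analytic Evans function whose zeros with $\lambda\ne0$ are the eigenvalues.

Suppose that this function vanishes at $\lambda=0$. Then there is a nontrivial solution tending to $0$ at $-\infty$ and to $(\Phi_+,0)$ at $+\infty$, where $\Phi_+$ lies in the span of the outgoing characteristic eigenvectors. Its component $\tilde z$ is a nonzero multiple of the derivative of the profile, so $\Phi_+$ is a nonzero multiple of $U_+-U_-$. This contradicts the Lopatinski condition. The lower bound on $|\lambda|$ follows by compactness.
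\end{proof}

\subsection{The first crossing}
Assume now that the family is spectrally stable at $\tau=0$ and unstable at $\tau=1$. By Lemma \ref{resolvent} and continuity of eigenvalues, $0<\tau_*<1$, and there are no unstable eigenvalues for $\tau\le\tau_*$. Moreover some $i\omega_*$, with $\omega_*>0$, is a limit of unstable eigenvalues along a sequence $\tau\downarrow\tau_*$. Let $\Sigma$ be the compact set of pairs $(\omega,\tau)$ such that $\omega\ne0$ is real and $i\omega$ is an eigenvalue of $L_\tau$.

\begin{lemma}\label{isolated}
Every point of $\Sigma$ with $\tau\le\tau_*$ is isolated in $\Sigma$.
\end{lemma}

\begin{proof}
Otherwise take a nonisolated point $(\omega_0,\tau_0)$ with $\tau_0$ least. Then $0<\tau_0\le\tau_*$. The nearby eigenvalues are given by finitely many convergent Puiseux series
\[
i\omega_0+\sum_{k\ge1}c_k(\tau-\tau_0)^{k/d}.
\]
On each side of $\tau_0$, the real part of each determination either vanishes identically or has no zeros near $\tau_0$. One of them vanishes identically, and by minimality this happens for $\tau>\tau_0$. We may therefore suppose that all $c_k$ are imaginary.

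If only integer powers occur, the eigenvalue is also imaginary for $\tau<\tau_0$, contradicting minimality. Otherwise let $k/d$ be the least noninteger exponent with $c_k\ne0$. For $\tau<\tau_0$ the determinations have real parts
\[
|\tau-\tau_0|^{k/d}\Big(\Re\big(c_ke^{i\pi k(2j+1)/d}\big)+o(1)\Big),\qquad 0\le j<d .
\]
The leading coefficients sum to zero, and the one with $j=0$ is nonzero. So one of them is positive. This gives an unstable eigenvalue with $\tau<\tau_*$, which is impossible.
\end{proof}

For $j\ge1$ let $\Pi_j(\tau)$ be the spectral projection of $L_\tau$ for the eigenvalues that tend to $ij\omega_*$ as $\tau\to\tau_*$. Only finitely many $\Pi_j$ are nonzero. In a basis depending continuously on $\tau$, let $M_j(\omega,\tau)$ be the matrix of $ij\omega-L_\tau$ on the range of $\Pi_j$.

By Lemma \ref{isolated}, $M_j$ is invertible in a punctured neighborhood of $(\omega_*,\tau_*)$. The number $d_j$ of unstable eigenvalues in the $j$th group, counted with multiplicity, is therefore constant for $\tau$ slightly above $\tau_*$, and
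\begin{equation}\label{cross}
d_j\ge0,\qquad d_1>0 .
\end{equation}
Apply the argument principle to a small right half-disc about $ij\omega_*$, at values of $\tau$ on either side of $\tau_*$. It shows that $\det M_j$ has winding number $d_j$ about $(\omega_*,\tau_*)$, for an orientation of the plane that is the same for all $j$.

\subsection{Proof of Theorem \ref{hopf}}
\begin{proof}[Proof of (i)]
Keep $v_+$ fixed and replace $(B,b_+)$ by $\tau(B,b_+)$. Define $b_-$ by the first relation of \eqref{jump}, and $a$ by
\[
a(v_+^{-\gamma}-1)=1-v_+-(b_+^2-b_-^2)/2 .
\]
The ratio $(v_+-B^2)/(1-B^2)$ is nonincreasing in $\tau$, so $b_+^2-b_-^2$ is nondecreasing. Hence $a(\tau)\ge a(1)>0$, and we have an analytic family of fast shocks. At $\tau=0$ the field vanishes and the shock is spectrally stable; see Appendix \ref{a:energy}.
\end{proof}

\begin{proof}[Proof of (ii)]
\emph{Step 1: formulation.} As in \cite{TZ}, we use Lagrangian coordinates to avoid a loss of derivatives. Rescale time so that it ranges over $\TT=\R/2\pi\mathbb Z$. Let $\mathcal X$ be the space of real $W\in C(\TT;H^1)$ with $\tilde z\in L^2(\TT;H^2)$. The perturbation equations are
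\begin{equation}\label{pert}
\omega W_t=L_\tau W+\mathcal N_\tau(W).
\end{equation}
The first component of $\mathcal N_\tau$ is zero. The highest-order terms in the others are of the types $\tilde v\tilde z_{xx}$ and $\tilde v_x\tilde z_x$. These are bounded in $L^2(\TT\times\R)$ by $C\|W\|_{\mathcal X}^2$, since $\tilde v_x\in L^\infty_tL^2_x$ and $\tilde z_x\in L^2_tL^\infty_x$. So $\mathcal N_\tau:\mathcal X\to L^2(\TT;\mathcal H)$ vanishes at $0$, is continuous in $\tau$, and has Lipschitz constant $O(r)$ on the ball of small radius $r$.

We impose \eqref{pert} only on the nonzero Fourier modes in $t$. For the mean $\langle W\rangle$, we average the conservation laws \eqref{red} in $t$ and integrate in $x$. This gives
\begin{equation}\label{mean}
\langle\tilde v\rangle=\langle\tilde u\rangle,\qquad
\mathcal L_\tau\langle\tilde z\rangle=\langle\mathcal N^0_\tau(W)\rangle .
\end{equation}
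Here $\mathcal L_\tau$ is the linearized profile operator, and $\mathcal N^0_\tau:\mathcal X\to L^2(\TT;H^1)$ satisfies the same bounds as $\mathcal N_\tau$. By Proposition \ref{profile}, $\mathcal L_\tau:H^2\to H^1$ is onto, with kernel spanned by the derivative of the profile. It becomes invertible under the phase condition $\langle\tilde u\rangle(0)=0$.

These conditions imply \eqref{red}. Indeed, the residuals in \eqref{pert} are independent of $t$. The first three have mean zero by \eqref{mean}, so they vanish. The fourth, multiplied by the positive function $v+\tilde v$, is then the residual of the fourth conservation law. That residual has mean zero, so the fourth vanishes too.

\emph{Step 2: reduction.} For $j\ge1$ prescribe $\mathbf c_j=\Pi_jW_j$, and require
\begin{equation}\label{LS}
(I-\Pi_j)W_j=(ij\omega-L_\tau)^{-1}(I-\Pi_j)\,\mathcal N_\tau(W)_j .
\end{equation}
The inverse is taken on the range of $I-\Pi_j$, and negative modes are determined by conjugation.

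The linear solution operator in \eqref{LS} is bounded from $L^2(\TT;\mathcal H)$ to $\mathcal X$, uniformly for $(\omega,\tau)$ near $(\omega_*,\tau_*)$. To see this, note that \eqref{hf} and Parseval's identity bound $\tilde v$ in $L^2_tH^1_x$, and $\tilde z$ in $L^2_tH^2_x\cap H^1_tL^2_x\subset C_tH^1_x$. The first equation then bounds $\omega\tilde v_t+\tilde v_x$ in $L^2_tH^1_x$, and integration along characteristics bounds $\tilde v$ in $C_tH^1_x$. By density of finite Fourier sums, the operator is strongly continuous in $(\omega,\tau)$.

The contraction principle now solves \eqref{mean}--\eqref{LS} for small $\mathbf c=(\mathbf c_j)$. The solution $W(\mathbf c,\omega,\tau)=O(|\mathbf c|)$ is continuous and equivariant under translation in $t$. The remaining equations are
\begin{equation}\label{reduced}
M_j(\omega,\tau)\mathbf c_j-\Pi_j\mathcal N_\tau(W)_j=0,\qquad j\ge1.
\end{equation}
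They form a finite-dimensional system, equivariant under $\mathbf c_j\mapsto e^{ijt}\mathbf c_j$, whose second term is $O(|\mathbf c|^2)$.

\emph{Step 3: solution of the reduced equations.} That \eqref{cross} forces bifurcation is a case of Ize's theorem \cite{I}; see also \cite{AY}. We give the short argument for this case. List the scalar coordinates of $\mathbf c$ as $c^1,\dots,c^d$, with Fourier indices $j_1,\dots,j_d$. Identify a small closed disc $\Delta$ about $(\omega_*,\tau_*)$, oriented as above, with a disc about $0$ in a complex variable $\sigma$. For small $r>0$ substitute $c^k=rz_k^{j_k}$, with $z$ in the unit sphere of $\C^d$. By equivariance, the left side of \eqref{reduced} becomes a continuous section of the bundle
\[
\mathcal O(j_1)\oplus\dots\oplus\mathcal O(j_d)\longrightarrow\Delta\times\C P^{d-1},
\]
whose rank equals the dimension of its base.

Over $\partial\Delta$ and for small $r$, this section is homotopic, through nonvanishing sections, to the one given by the terms $M_j\mathbf c_j$ alone. A loop of invertible complex matrices is determined up to homotopy by the winding number of its determinant. So the section is further homotopic over $\partial\Delta$ to
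\[
\big((\sigma-\sigma_k)^{n_k}z_k^{j_k}\big)_{k=1}^d .
\]
Here the $\sigma_k$ are distinct interior points of $\Delta$, and by \eqref{cross} the integers $n_k$ can be taken nonnegative and not all zero. This section is holomorphic. Its zeros are the isolated points at which $\sigma=\sigma_k$, $n_k>0$, and only the $k$th coordinate of $z$ is nonzero. Each has positive index, so the relative Euler number is positive. The original section must therefore vanish somewhere.

Letting $\Delta$ shrink and $r\to0$ gives the required solutions. They are nonconstant in $t$ because $\mathbf c\ne0$.
\end{proof}

\appendix
\section{Shock profiles}\label{a:prof}
\begin{proof}[Proof of Proposition \ref{profile}]
The characteristic speeds of \eqref{red} are $1\pm c_{\rm s}$ and $1\pm c_{\rm f}$, where $c_{\rm s}^2\le c_{\rm f}^2$ are the eigenvalues of
\[
\mathsf C=\begin{pmatrix}-p_v+b^2/v&-Bb/v\\-Bb/v&B^2/v\end{pmatrix}.
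\]
At an endstate $\det(I-\mathsf C)=(1-B^2/v)H_v$ and $1-B^2/v>0$. Thus $c_{\rm f}<1$ upstream and $c_{\rm s}<1<c_{\rm f}$ downstream, and the shock is a Lax $1$-shock.

Downstream, the eigenvector $(r_1,r_2)$ of $\mathsf C$ for $c_{\rm f}^2$ can be taken with $r_1>0\ge r_2$. In the variables $U=(v,u,w,vb)$, the left eigenvector for the speed $1-c_{\rm f}$ is
\[
\big(c_{\rm f}r_1,\ r_1,\ r_2,\ (Br_2-br_1)/(c_{\rm f}v)\big).
\]
Its product with $U_+-U_-=(v_+-1,\ v_+-1,\ B(b_+-b_-),\ B^2(b_+-b_-))$ is negative. So $U_+-U_-$ is not in the span of the outgoing eigenvectors, which is the Lopatinski condition.

The Jacobian of \eqref{prof} is $\operatorname{diag}(\kappa,\mu,1)^{-1}$ times the symmetric matrix
\[
\begin{pmatrix}h_v&0&b\\0&1&-B\\b&-B&v\end{pmatrix}.
\]
At an endstate the lower right $2\times2$ block is positive definite, with Schur complement $H_v$. This gives the stated types of the rest points. If $b_-=0$, the profile has $w=b=0$ and solves the scalar equation $\kappa v'=h(v)-J$. So assume $b_->0$.

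An eigenvector $(V_1,V_2,V_3)$ for the downstream eigenvalue $-k<0$ satisfies
\[
(1+\mu k)V_2=BV_3,\qquad \Big(v_++k-\frac{B^2}{1+\mu k}\Big)V_3=-b_+V_1 .
\]
Hence one branch of the stable manifold has $-v'>0$, $w'\ge0$, and $b'>0$ for large $y$. As long as $b>0$, the linear system satisfied by $(-v',w',b')$ has nonpositive off-diagonal entries. These signs therefore persist as $y$ decreases.

While the signs persist, \eqref{prof} gives $w\ge Bb$, then $(v-B^2)b>E$, and then $H(v)<h(v)+b^2/2<J$. Thus $v_+<v<1$, $b_-<b<b_+$, and $w_-\le w\le w_+$. So the branch is global, bounded, and monotone. It tends to a rest point with $v>v_+$, which must be the upstream state. On the other branch the signs are reversed, so $b>b_+$ and $v<v_+$ throughout, and it gives no connection.
\end{proof}

\begin{proof}[Proof of Proposition \ref{subshock}]
The functions $v,w,b$ are monotone and bounded, and $b'$ is bounded. By Helly's theorem, every sequence $(\kappa,\mu)\to0$ has a subsequence along which they converge pointwise. In the limit,
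\[
h(v)+b^2/2=J,\qquad w=Bb,\qquad b'=(v-B^2)b-E
\]
almost everywhere. For $y>0$ we have $v_+\le v\le v_*$ and $b\le b_+$. Since $h$ decreases on $[v_+,v_*]$, the first identity forces $v=v_+$ and $b=b_+$. For $y<0$ we have $v\ge v_*$, and we obtain \eqref{prec}. Its solution is unique, and it tends to the upstream state because there is no intermediate rest point. By monotonicity, convergence is uniform away from $0$.

The convergence of $b'$ follows from \eqref{prof}. That of $w'$ follows from
\[
w'(y)=B\int_0^\infty e^{-r}b'(y+\mu r)\,dr .
\]
Finally, $\kappa v'\le h(v)-h(v_+)$, and the right side is negative and bounded away from zero near $v_*$. So $v$ crosses a fixed neighborhood of $v_*$ within a distance $C\kappa$, which gives the last assertion.
\end{proof}

\section{Energy estimates}\label{a:energy}
Both estimates use the effective velocity, as in He and Huang \cite{HH} and the earlier work cited there.

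\subsection{Stability for zero field}
Let $B=0$ and $b\equiv0$, and consider an eigenfunction with $\Re\lambda\ge0$, $\lambda\ne0$. It decays exponentially, as does its integrated variable $\Phi$. Put $V=\Phi_1$ and $S=\Phi_2-\kappa V_x/v$. Then
\[
(\lambda+\partial_x)V=S_x+\kappa(V_x/v)_x,\qquad(\lambda+\partial_x)S=|p_v|V_x .
\]
Testing against $V$ and $S/|p_v|$ gives the identity of \cite{HH},
\[
\Re\lambda\int\Big(|V|^2+\frac{|S|^2}{|p_v|}\Big)-\frac12\int\Big(\frac1{|p_v|}\Big)_x|S|^2+\kappa\int\frac{|V_x|^2}{v}=0 .
\]
Since $v_x<0$, all three terms are nonnegative. Hence $V=0$ and $\tilde v=\tilde u=0$. The other two equations are
\[
(\lambda+\partial_x)\tilde w=\mu(\tilde w_x/v)_x,\qquad v(\lambda+\partial_x)\Phi_4=(\Phi_{4,x}/v)_x .
\]
Testing against $\tilde w$ and $\Phi_4$, as in \cite{BHZ}, and using $v_x<0$ again, shows that both vanish.

\subsection{High-frequency bounds}
We prove \eqref{hf}. Let $(\lambda-L)W=\mathbf f=(f_0,f_1,f_2,f_3)$, with $\Re\lambda\ge0$ and $|\lambda|$ large, and write $\|\cdot\|$ for the $L^2$ norm. The equations for $\tilde z$ have a positive diagonal diffusion matrix, and their other terms contain at most first derivatives of $W$. The usual parabolic estimate gives
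\begin{equation}\label{par}
|\lambda|\,\|\tilde z\|+|\lambda|^{1/2}\|\tilde z_x\|+\|\tilde z_{xx}\|\le C\big(\|\tilde v\|_{H^1}+\|\mathbf f\|_{\mathcal H}\big).
\end{equation}
Together with $\lambda\tilde v=\tilde u_x-\tilde v_x+f_0$, this implies
\begin{equation}\label{low}
\|\tilde v\|+\|\tilde z\|_{H^1}\le C|\lambda|^{-1/2}\big(\|\tilde v\|_{H^1}+\|\mathbf f\|_{\mathcal H}\big).
\end{equation}
The function $\varrho=\kappa(\tilde v/v)_x-\tilde u$ satisfies
\[
(\lambda+\partial_x)\varrho=(p_v\tilde v+b\tilde b)_x-f_1+\kappa(f_0/v)_x .
\]
Since $\tilde v_x=v\varrho/\kappa+O(|\tilde v|+|\tilde u|)$, this is a transport equation with damping coefficient $v|p_v|/\kappa\ge c_0>0$. Testing against $\varrho$ yields
\[
\|\tilde v\|_{H^1}\le C\big(\|\tilde v\|+\|\tilde z\|_{H^1}+\|\mathbf f\|_{\mathcal H}\big).
\]
By \eqref{low}, $\|\tilde v\|_{H^1}\le C\|\mathbf f\|_{\mathcal H}$ for large $|\lambda|$. Now \eqref{par} gives \eqref{hf}.

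\end{document}
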